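\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

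\title{Visible Embeddings and the Staircases of Polydisks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which ellipsoid embeddings into a closed rational symplectic four-manifold $M$ can be seen in an almost toric fibration. The ellipsoid $E(a_1,a_2)$ is visible exactly when it embeds and $a_1+a_2\le c_1(M)\cdot[\omega]$. Hence almost toric fibrations compute the whole ellipsoid embedding function of $M$ up to the accumulation point, and the only obstructions there are the volume and the perfect classes. Mutations of the standard quadrilateral do not suffice for this, already for a one-point blowup of $\CP^2$.

As applications, we list all $b$ for which the polydisk $P(1,b)$ has an infinite staircase, and we prove a conjecture of Magill on full fillings.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much of the ellipsoid embedding problem for a rational surface can be read off from almost toric fibrations. Throughout, $M$ is $\CP^2$, a blowup of $\CP^2$ at any number of points, or $S^2\times S^2$. It carries any symplectic form $\omega$ whose {\bf perimeter} $\Per:=c_1(M)\cdot[\omega]$ is positive. By \cite{LMN}, these are exactly the rational surfaces that have an almost toric fibration. We put $\Vol:=[\omega]^2$. Our running examples are $H_b:=\CP^2_1\#\overline{\CP}{}^2_b$ for $0<b<1$ and $P_b:=S^2_1\times S^2_b$ for $b\ge1$.

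A triangle at a smooth corner of an almost toric base gives an embedded ellipsoid. Casals--Vianna \cite{CV} and Cristofaro-Gardiner--Holm--Mandini--Pires \cite{AADT} built the monotone staircases in this way, and McDuff--Siegel \cite{McSi} found the matching obstructions in the same diagrams. For nonmonotone forms, Magill \cite{M1,M2,M3} analyzed particular sequences of mutations, mainly for $H_b$. In \cite[Section 1.3]{M2} she expects that diagrams give the entire embedding function of $H_b$ before the accumulation point, and she asks which embeddings they detect after it. We answer both questions for every $M$.

\begin{mainthm}\label{thm:A}
The ellipsoid $E(a_1,a_2)$ is visible in an almost toric fibration of $M$ if and only if it embeds in $M$ and $a_1+a_2\le\Per$.
\end{mainthm}

\begin{mainthm}\label{thm:B}
Up to the accumulation point, every optimal ellipsoid embedding into $M$ is visible. Each one either fills the volume or is matched by a visible obstruction coming from a perfect class. In particular, every increasing staircase is ATF-visible.
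\end{mainthm}

The precise statements are Theorems~\ref{thm:visible} and~\ref{thm:function}. Our fibrations may have their nodes anywhere in the base, whereas \cite{M2} works with the convex quadrilaterals obtained by mutating the moment polygon. The extra freedom is necessary.

\begin{mainthm}\label{thm:C}
For $b=5/8$, the point $z=7$ lies before the accumulation point of $H_b$. The optimal embedding of $E(1,7)$ is not a limit of the embeddings visible in the quadrilaterals obtained by mutating the moment polygon of $H_b$.
\end{mainthm}

The infinite staircases of $H_b$ were classified in the series \cite{ICERM,MM,MMW,M1,MPW}. For $P_b$, or equivalently for the polydisk $P(1,b)$, examples were found in \cite{FM,Usher,REU}. A classification parallel to that of $H_b$ was anticipated in \cite{REU,MPW} and is listed as open in \cite{M2}. We obtain it from Theorem~\ref{thm:B}.

\begin{mainthm}\label{thm:D}
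The manifold $P_b$ has an infinite staircase if and only if $b=1$ or its accumulation point lies in an explicit countable union $K$ of Cantor sets. All of these staircases, the decreasing ones included, are ATF-visible.
\end{mainthm}

The set $K$ is defined in Section~\ref{ss:introP}. Finally, we prove \cite[Conjecture 1.3.6]{M2} together with its analogue for $P_b$.

\begin{mainthm}\label{thm:E}
Let $M$ be $H_b$ or $P_b$. Some ellipsoid $E(1,z)$ with $z$ before the accumulation point fully fills a rescaling of $M$ if and only if $[\omega]$ is proportional to a perfect class.
\end{mainthm}

The paper is organized as follows. Section~\ref{s:curves} identifies perfect classes with curves on blowups of a nodal anticanonical curve. Section~\ref{s:visible} builds the fibrations and proves Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{s:HP} proves Theorems~\ref{thm:C} and~\ref{thm:E}, and Section~\ref{s:poly} proves Theorem~\ref{thm:D}.

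\subsection{Visible embeddings and obstructions}

A {\bf concave region} $\Omega\subset\R^2_{\ge0}$ is the region under the graph of a continuous convex function that decreases from $(0,a_2)$ to $(a_1,0)$. We call this graph the {\bf upper boundary}, and write $\Omega^\circ$ for $\Omega$ with the upper boundary removed. The toric domain $X_\Omega\subset\C^2$ is the preimage of $\Omega^\circ$ under the moment map. The triangle $T(a_1,a_2)$ gives the ellipsoid $E(a_1,a_2)$. For $p,q>0$ let
\[
\psi_\Omega(p,q):=\min\{pu_1+qu_2 \mid (u_1,u_2)\text{ in the upper boundary}\},
\]
so that $\psi_{T(a_1,a_2)}(p,q)=\min(pa_1,qa_2)$.

\begin{definition}
An almost toric fibration of $M$ {\bf displays} $\Omega$ if $\Omega^\circ$ is isomorphic, as an integral affine manifold with corners, to an open subset of the base containing no nodes. We say that $X_\Omega$ is {\bf visible} if for each $r<1$ some fibration displays $r\Omega$. We say that $X_\Omega$ {\bf embeds} if $X_{r\Omega}$ embeds symplectically for each $r<1$.

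A triangle is a {\bf visible obstruction} if some fibration displays it and has a node on its hypotenuse whose eigenline runs along the hypotenuse.
\end{definition}

The last notion is that of \cite{McSi}, where the hypotenuse is a nodal ray of a convex diagram. A staircase is {\bf ATF-visible} if infinitely many of its nonsmooth points come from visible embeddings that fill the volume or are matched by visible obstructions.

For coprime $p,q>0$ let $W(p,q)=(m_1,m_2,\dots)$ be the integral weight sequence. A class $A\in H_2(M;\Z)$ is {\bf $(p,q)$-perfect} if $A-\sum m_iE_i$ is an exceptional class in the corresponding blowup. We allow $p<q$, we regard $(p,q)$ as part of the data, and we call $p/q$ the {\bf center}.

\begin{thm}\label{thm:visible}
For a concave region $\Omega$ the following are equivalent.
\begin{itemize}
\item[(i)] $X_\Omega$ is visible in $M$.
\item[(ii)] $X_\Omega$ embeds in $M$, and $a_1+a_2\le\Per$.
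\item[(iii)] $2\Area(\Omega)\le\Vol$, $\ a_1+a_2\le\Per$, and $\psi_\Omega(p,q)\le\omega(A)$ for every $(p,q)$-perfect class $A$.
\end{itemize}
\end{thm}

For $z\ge1$ let $c_M(z)$ be the infimum of the $\la$ such that $E(1,z)$ embeds in $(M,\la\omega)$, and put
\[
V(z):=\sqrt{\frac z{\Vol}},\qquad \ell(z):=\frac{1+z}{\Per},\qquad \mu_A(z):=\frac{\min(p,qz)}{\omega(A)}.
\]
If $\Per^2\ge4\Vol$, the {\bf accumulation point} $z_\infty$ is the solution $z\ge1$ of $V(z)=\ell(z)$. We have $\ell<V$ before $z_\infty$ and $\ell>V$ after it. By \cite[Theorem 1.13]{AADT}, if $c_M$ has an {\bf infinite staircase}, meaning infinitely many nonsmooth points, then these points converge to $z_\infty$ and $z_\infty$ is {\bf unobstructed}, meaning $c_M(z_\infty)=V(z_\infty)$. The staircase is {\bf increasing} or {\bf decreasing} according to the side on which infinitely many of the points lie. It may be both.

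\begin{thm}\label{thm:function}
\begin{itemize}
\item[(i)] For all $z\ge1$,
\begin{equation}\label{eq:formula}
\max\{c_M(z),\ell(z)\}=\max\Big\{V(z),\ \ell(z),\ \sup_{A\text{ perfect}}\mu_A(z)\Big\}.
\end{equation}
In particular, $c_M=\max\{V,\sup_A\mu_A\}$ on $[1,z_\infty]$.
\item[(ii)] The optimal embedding at $z$ is visible if and only if $c_M(z)\ge\ell(z)$.
\item[(iii)] Near a point $z$ with $c_M(z)>\max\{V(z),\ell(z)\}$, the function $c_M$ is the maximum of finitely many $\mu_A$. Moreover, $c_M(z)=\mu_A(z)$ for a perfect class $A$ whose triangle $T_A:=T(\omega(A)/p,\omega(A)/q)$ is a visible obstruction.
\end{itemize}
\end{thm}

\begin{example}\label{ex:six}
By the computation in \cite{McSch}, the optimal embeddings into $\CP^2$ are visible exactly for $z\le7$. For $H_b$ and $P_b$ we have $z_\infty\ge3+2\sqrt2$, and the exceptional class $c_1-2E_1-E_2-\dots-E_6$ gives $c_M\ge\ell$ on $[5,6]$. So for every $b$ the optimal embeddings are visible on all of $[1,6]$.
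\end{example}

\subsection{Staircases for polydisks}\label{ss:introP}

Put $z_*:=3+2\sqrt2$ and $\tau(z):=\sqrt{z^2-6z+1}$. The accumulation point $\acc(b)$ of $P_b$ increases from $z_*$ to $\infty$ as $b$ increases from $1$, and $z=\acc(b)$ exactly when $b=(1+z+\tau(z))/(1+z-\tau(z))$.

We recall the triples $\Tt=(\bx_\la,\bx_\mu,\bx_\rho)$ of vectors $\bx=(p,q,t)$ from \cite{MMW,MPW,M2}, normalized so that $t>0$. Let
\[
\mathcal B_n:=\big((n+6,1,n+3),\ (n^2+11n+29,\,n+4,\,n^2+8n+13),\ (n+8,1,n+5)\big).
\]
The maps $S(p,q,t):=(6p-q,p,t)$ and $R(p,q,t):=(6p-35q,p-6q,t)$ act on the entries of a triple, and $R$ also reverses their order. The {\bf seeds} are the triples $S^iR^\delta\mathcal B_n$ with $i\ge0$, $\delta\in\{0,1\}$, and $n\ge1$ odd. The two mutations are
\[
x\Tt:=(\bx_\la,\ t_\la\bx_\mu-\bx_\rho,\ \bx_\mu),\qquad y\Tt:=(\bx_\mu,\ t_\rho\bx_\mu-\bx_\la,\ \bx_\rho).
\]
Let $\Cc$ be the set of entries of the triples $w\Tt$, where $\Tt$ is a seed and $w$ is a word in $x,y$. For $\bx\in\Cc$ the set
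\[
J_\bx:=\{z\ge z_*\mid (p+q)(1+z)-t\,\tau(z)<8\min(p,qz)\}
\]
will turn out to be an interval $(z_\bx^-,z_\bx^+)$. Define $s_0:=6$ and $s_{i+1}:=6-1/s_i$, and let
\[
K:=(z_*,\infty)\setminus\Big(\{s_0,s_1,\dots\}\cup\bigcup_{\bx\in\Cc}J_\bx\Big).
\]

\begin{thm}\label{thm:poly}
Let $b>1$ and $\zeta=\acc(b)$. The set $K$ is a union of Cantor sets, one for each seed.
\begin{itemize}
\item[(i)] The point $\zeta$ is unobstructed if and only if $\zeta\in K$ or $\zeta=s_i$ for some $i$.
\item[(ii)] If $\zeta\in K$, then $P_b$ has an increasing staircase if and only if $\zeta$ is not of the form $z_\bx^+$. It has a decreasing staircase if and only if $\zeta$ is not of the form $z_\bx^-$. At least one of the two occurs, and both kinds are ATF-visible.
\item[(iii)] If $\zeta=s_i$, then $P_b$ has no infinite staircase.
\end{itemize}
\end{thm}

The case $b=1$ is the Pell staircase of Frenkel--M\"uller \cite{FM}. Together with Theorem~\ref{thm:poly}, this gives Theorem~\ref{thm:D}.

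\subsection{Methods and remaining questions}

Following McDuff and Siegel \cite{McSi,MS3}, we place the ellipsoid at the node of an anticanonical curve and blow up there. The proper transform of that curve has area $\Per-a_1-a_2$. As long as this is positive, the embedding problem is a question about the ample cone of a Looijenga pair, and the ample cone is governed by the $(-1)$-curves \cite{GHK}. Ample classes on weighted blowups were used to construct optimal ellipsoids by Evans \cite{EvSesh}. We instead turn the ample class into a fibration using the theorem of Li--Min--Ning \cite{LMN}, and then glue the ellipsoid back into the base.

The Cantor structure in Section~\ref{s:poly} follows the pattern found for $H_b$ in \cite{MMW}, and we use Magill's theorem that the vectors in $\Cc$ are perfect. What is new there is that \eqref{eq:formula} removes the need to analyze nonperfect classes, except for the single value $b=4/3$.

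Magill \cite{M3} conjectures that when $z_\infty$ is unobstructed, the filling triangle is a limit of \emph{convex} diagrams. Theorem~\ref{thm:A} shows that this triangle is always visible. We do not prove that the diagrams can be chosen convex. Also, \eqref{eq:formula} does not determine $c_M$ where $c_M<\ell$.

\section{Perfect classes as curves}\label{s:curves}

In this section we attach to a concave polygon a class on a blowup of $M$, and we decide when this class is nef or ample.

We use the following facts from \cite{LL,Mc98}. The canonical class of a symplectic form on a rational surface is unique up to diffeomorphism, and cohomologous symplectic forms are diffeomorphic. The set of exceptional classes depends only on the canonical class and contains all holomorphic $(-1)$-curves. Exceptional classes have positive area for every symplectic form with that canonical class, and distinct ones intersect nonnegatively. We identify $H_2$ with $H^2$.

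\subsection{Blowing up a node}

If $M=S^2\times S^2$, let $D\subset\CP^1\times\CP^1$ be an irreducible nodal curve of bidegree $(2,2)$. Otherwise, realize $M$ by blowing up very general smooth points of a nodal plane cubic, and let $D$ be the proper transform. We may assume that the canonical class $K_M=-D$ is that of $\omega$. No curve of negative square is disjoint from $D$, since it would give a nontrivial relation in $\mathrm{Pic}(D)$ among the very general points.

A {\bf fan} $\Sigma$ is a sequence $v_1,\dots,v_N$ of integral vectors with positive entries, $N\ge2$, such that consecutive vectors in $(1,0),v_1,\dots,v_N,(0,1)$ form positively oriented bases of $\Z^2$. Any finite set of primitive positive vectors lies in a fan. Choose local coordinates in which the branches of $D$ at its node are the axes. Then $\Sigma$ prescribes an iterated toric blowup $\pi:M_\Sigma\to M$. The exceptional locus is a chain of curves $G_v$, $v\in\Sigma$. Together with the proper transform $D_0$ of $D$, it forms an anticanonical cycle $D_\Sigma$ of smooth rational curves.

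A {\bf $\Sigma$-polygon} is a concave region whose upper boundary consists of edges with normals in $\Sigma$. It is {\bf regular} if every $v\in\Sigma$ is the normal of an edge of positive length. For a $\Sigma$-polygon put
\[
L_\Omega:=\pi^*[\omega]-\sum_{v\in\Sigma}\psi_\Omega(v)\,G_v .
\]
This is the usual class $[\omega]-\sum w_iE_i$ given by the weights of $\Omega$. The standard toric formulas give
\begin{equation}\label{eq:numbers}
\begin{gathered}
L_\Omega\cdot G_v=\text{affine length of the edge with normal }v,\\
L_\Omega\cdot D_0=\Per-a_1-a_2,\qquad L_\Omega^2=\Vol-2\Area(\Omega).
\end{gathered}
\end{equation}
Similarly, for $A\in H_2(M;\Z)$ and $(p,q)\in\Sigma$, the class $A-\sum m_iE_i$ with $(m_i)=W(p,q)$ is
\[
\tilde A:=\pi^*A-\sum_{v\in\Sigma}\psi_{T(q,p)}(v)\,G_v .
\]
It is the unique lift of $A$ that meets $G_{(p,q)}$ once and has zero intersection with the other $G_v$. If $A$ is $(p,q)$-perfect, then
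\begin{equation}\label{eq:perfect}
c_1(A)=p+q,\quad A^2=pq-1,\quad \tilde A\cdot D_0=0,\quad L_\Omega\cdot\tilde A=\omega(A)-\psi_\Omega(p,q).
\end{equation}
For a $(p,q)$-perfect class $A$ and a different $(p',q')$-perfect class $A'$, the inequality $\tilde A\cdot\tilde A'\ge0$ reads
\begin{equation}\label{eq:positivity}
A\cdot A'\ge\min(pq',p'q).
\end{equation}

\subsection{Negative curves}

\begin{lemma}\label{lem:curves}
Every irreducible curve $C\not\subset D_\Sigma$ with $C^2<0$ is a $(-1)$-curve meeting $D_\Sigma$ once. If it meets $D_0$, it is a $(-1)$-curve of $M$. If it meets $G_{(p,q)}$, its class is $\tilde A$ for a $(p,q)$-perfect class $A$. Conversely, every $(p,q)$-perfect class with $(p,q)\in\Sigma$ arises in this way.
\end{lemma}

\begin{proof}
Adjunction gives $C^2-C\cdot D_\Sigma\ge-2$. So $C$ is either a $(-1)$-curve with $C\cdot D_\Sigma=1$, or a $(-2)$-curve disjoint from $D_\Sigma$. In the second case it would be a negative curve of $M$ disjoint from $D$, which is impossible. The description of $C$ now follows from the uniqueness of the lift $\tilde A$.

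Conversely, let $A$ be perfect. Kähler classes are positive on $\tilde A$ and negative on the canonical class $-D_\Sigma$, so $-D_\Sigma-\tilde A$ is not effective. By Riemann--Roch, $\tilde A$ is effective. Since $\tilde A^2=-1$, some component $C$ of an effective representative has $\tilde A\cdot C<0$, and then $C^2<0$. As $\tilde A$ is nonnegative on each component of $D_\Sigma$, the curve $C$ is a $(-1)$-curve. Distinct exceptional classes intersect nonnegatively, so $[C]=\tilde A$.
\end{proof}

\begin{rmk}
The image $\pi(C)$ is a rational algebraic curve, smooth apart from a $(p,q)$-cusp. The proof applies to every del Pezzo surface with an irreducible nodal anticanonical curve, since such a surface has no $(-2)$-curves. So on these surfaces every perfect class is represented by an algebraic unicuspidal curve, as predicted in \cite[Conjecture G]{McSi}.
\end{rmk}

\begin{lemma}\label{lem:nef}
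Let $\Omega$ be a $\Sigma$-polygon satisfying Theorem~\ref{thm:visible}(iii). Then $L_\Omega$ is nef. Suppose also that $\Omega$ is regular, $2\Area(\Omega)<\Vol$, and $a_1+a_2<\Per$. Then $L_\Omega$ is positive on every irreducible curve, except for the curves in classes $\tilde A$ with $\psi_\Omega(p,q)=\omega(A)$.
\end{lemma}

\begin{proof}
For the components of $D_\Sigma$, use \eqref{eq:numbers}. For the other negative curves, use Lemma~\ref{lem:curves} and \eqref{eq:perfect}. The class $L_\Omega$ has nonnegative square and is positive on the pullback of an ample class of $M$, so it lies in the closed forward cone. Curves of nonnegative square are therefore covered by the light cone lemma.
\end{proof}

\begin{lemma}\label{lem:obs}
\begin{itemize}
\item[(i)] If $X_\Omega$ embeds in $M$, then $\psi_\Omega(p,q)\le\omega(A)$ for every $(p,q)$-perfect class $A$.
\item[(ii)] For each $\eps>0$, only finitely many perfect classes satisfy $\omega(A)^2\le(1-\eps)pq\,\Vol$.
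\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $s=\psi_\Omega(p,q)/pq$. Then $\Omega\supset T(sq,sp)$. By \cite{Mc09}, an embedding of $E(sq,sp)$ makes $[\omega]-r\sum m_iE_i$ a symplectic class for $0<r<s$. It is positive on $\tilde A$, so $\omega(A)\ge spq$.

For (ii), the Hodge index theorem gives $\omega(A)^2\ge(pq-1)\Vol$, so $pq\le1/\eps$. Then $A^2$ and $\omega(A)$ are bounded. Since $[\omega]^\perp$ is negative definite, there are finitely many such $A$.
\end{proof}

\section{Constructing the fibrations}\label{s:visible}

We first display regular polygons and then deduce the general statements. For background on almost toric fibrations, see \cite{S,Evans}.

\subsection{Regular polygons}

The main input is the following theorem of Li--Min--Ning \cite{LMN}. Let $D'$ be a cycle of embedded symplectic spheres in a rational symplectic four-manifold. Suppose that the spheres meet positively and orthogonally, and that $D'$ is Poincar\'e dual to $c_1$. Then there is an almost toric fibration over a disk for which $D'$ is the preimage of the boundary. Positive transverse intersections can be made orthogonal by a small isotopy.

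\begin{prop}\label{prop:realize}
Let $\Omega$ be a regular $\Sigma$-polygon satisfying Theorem~\ref{thm:visible}(iii), with $2\Area(\Omega)<\Vol$ and $a_1+a_2<\Per$. Suppose there is a vector $v_0\in\Sigma$ such that every perfect class with $\psi_\Omega(p,q)=\omega(A)$ has $(p,q)=v_0$. Then some fibration of $M$ displays $\Omega$. If such a class exists, this fibration has a node on the edge with normal $v_0$, and its eigenline runs along that edge.
\end{prop}

\begin{proof}
Suppose first that there is no such class. By Lemma~\ref{lem:nef} and the Nakai--Moishezon criterion for real classes \cite{CP}, the class $L_\Omega$ is Kähler. So $M_\Sigma$ has a symplectic form in class $L_\Omega$ and an almost toric fibration $\Phi:M_\Sigma\to B_\Sigma$ with boundary divisor isotopic to $D_\Sigma$.

{\bf Gluing.} Let $\Gamma\subset\partial B_\Sigma$ be the chain of edges under the spheres $G_v$. The integral affine structure near $\Gamma$ is determined by the areas and self-intersections of these spheres. By \eqref{eq:numbers}, these agree with the data of the upper boundary of $\Omega$, viewed as part of the boundary of $\R^2_{\ge0}\setminus\Omega^\circ$. So we can identify a neighborhood $U$ of $\Gamma$ with a neighborhood of the upper boundary in $\R^2_{\ge0}\setminus\Omega^\circ$. After shrinking $U$, the fibration over $U$ is the standard toric one \cite{S}.

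Remove $\Phi^{-1}(\Gamma)$ from $M_\Sigma$. Glue in the preimage of $U\cup\Omega$ in $\C^2$, along $\Phi^{-1}(U\setminus\Gamma)$. The result is a closed symplectic manifold $M'$ with an almost toric fibration over $B_\Sigma\cup\Omega$, and this fibration displays $\Omega$.

{\bf Identifying $M'$.} Both $M'$ and $M$ are obtained from $M_\Sigma$ by replacing a regular neighborhood of the chain $\bigcup G_v$ with a four-ball. So there is a diffeomorphism $M'\to M$ that is the identity on the complement of this neighborhood. The complement carries all of $H_2(M)$, and there $L_\Omega$ restricts to $[\omega]$. Thus the two symplectic forms are cohomologous, and $M'$ is symplectomorphic to $M$.

{\bf The case of equality.} Let $C_1,\dots,C_m$ be the curves on which $L_\Omega$ vanishes. They are $(-1)$-curves meeting $G_{v_0}$. By the Hodge index theorem they are finite in number and pairwise disjoint. Contract them to get a surface $\overline M$ with an anticanonical cycle. By Lemma~\ref{lem:nef}, $L_\Omega$ descends to a Kähler class $\overline L$. Choose a fibration of $\overline M$ as above.

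For small $\delta>0$, move the edge under the image $\overline G$ of $G_{v_0}$ outward by $\delta$. This changes the symplectic class to $\overline L+\delta\overline G$. Then perform $m$ disjoint almost toric blowups of size $\delta$ along that edge \cite[Section 5.4]{S}. The new nodes are at affine distance $\delta$ from the edge, and their eigenlines are parallel to it. The resulting manifold, with its boundary divisor, is diffeomorphic to $(M_\Sigma,D_\Sigma)$. Its symplectic class is
\[
L_\Omega+\delta\Big(G_{v_0}+\sum C_i\Big)-\delta\sum C_i=L_{\Omega_\delta},
\]
where $\Omega_\delta\subset\Omega$ is obtained by moving the edge with normal $v_0$ toward the origin by $\delta$.

Now glue in $\Omega_\delta$ and identify the result with $M$ as before. The strip between the new nodes and $\Omega_\delta$ contains no nodes. It is swept out by segments parallel to the edge, running between the two neighboring edges, so it is isomorphic to $\Omega^\circ\setminus\Omega_\delta^\circ$. Hence $\Omega$ is displayed, with the new nodes on its edge.
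\end{proof}

\subsection{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\begin{proof}[Proof of Theorem~\ref{thm:visible}]
Suppose a fibration displays $r\Omega$. The preimage of $r\Omega^\circ$ is symplectomorphic to $X_{r\Omega}$. The boundary of the base has affine length $\Per$ by \cite[Proposition 8.2]{S}, and it contains the two legs of $r\Omega^\circ$. So $r(a_1+a_2)\le\Per$, and (i) implies (ii). By Lemma~\ref{lem:obs}(i), (ii) implies (iii).

Assume (iii) and let $r<r'<1$. Approximate $\Omega$ by a concave polygon with rational normals, and resolve its vertices by adding small edges. This gives a regular polygon $\Omega'$ with $r\Omega\subset\Omega'\subset r'\Omega$. All the inequalities in (iii) are strict for $\Omega'$, so Proposition~\ref{prop:realize} displays $\Omega'$, and hence $r\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:function}]
Apply Theorem~\ref{thm:visible} to $T(1/\la,z/\la)$. Conditions (ii) and (iii) say that $\la$ is at least the left and the right side of \eqref{eq:formula}, respectively. This proves (i) and (ii). Since $\mu_A(z)\le\sqrt{pqz}/\omega(A)$, Lemma~\ref{lem:obs}(ii) gives the first statement of (iii).

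For the second, let $T$ be the optimal triangle at $z$. We have $\mu_A(z)=c_M(z)$ exactly when $T_A\subset T$. There are finitely many such classes, and at least one. Choose $A$ so that $T_A$ has the least area. Then $T_A$ satisfies Theorem~\ref{thm:visible}(iii), with strict area and perimeter inequalities. Any perfect class $A'$ giving equality for $T_A$ has $T_{A'}\subset T_A$. So $T_{A'}=T_A$, and $A'$ has the same pair $(p,q)$ as $A$. By Lemma~\ref{lem:obs}(ii), the ratios $\psi_{T_A}(p',q')/\omega(A')$ for all other perfect classes are bounded away from $1$.

Resolve the two ends of the hypotenuse of $T_A$ by adding very small edges. This gives a regular polygon $\Omega\supset T_A$, close to $T_A$, with an edge on that hypotenuse. Proposition~\ref{prop:realize} applies to $\Omega$ and shows that $T_A$ is a visible obstruction.
\end{proof}

\section{The surfaces $H$ and $P$}\label{s:HP}

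From now on $M$ is $H_b$ or $P_b$. After setting up coordinates, we prove Theorems~\ref{thm:C} and~\ref{thm:E}.

\subsection{Coordinates}

As in \cite{MM,M2}, attach to $\bx=(p,q,t)\in\R^3$ the class
\[
A(\bx):=\begin{cases}
\big(\tfrac18(3(p+q)+t);\ \tfrac18(p+q+3t)\big)&\text{for }H,\\[2pt]
\big(\tfrac14(p+q+t),\ \tfrac14(p+q-t)\big)&\text{for }P,
\end{cases}
\]
in the usual bases. In both cases $c_1(A(\bx))=p+q$ and $8A(\bx)\cdot A(\bx')=(p+q)(p'+q')-tt'$. By \eqref{eq:perfect}, a $(p,q)$-perfect class is $A(\bx)$ for a unique integer $t$, which satisfies
\begin{equation}\label{eq:t}
t^2=p^2-6pq+q^2+8 .
\end{equation}
We then call $\bx$ perfect and write $z_\bx=p/q$. For $P$, the integer $t$ is even, and interchanging the factors changes its sign. Define
\[
\chi(\bx,\bx'):=A(\bx)\cdot A(\bx')-pq'=\tfrac18\,(pp'+qp'+qq'-7pq'-tt').
\]
This form is invariant under $S$, and $\chi(R\bx,R\bx')=\chi(\bx',\bx)$. By \eqref{eq:positivity},
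\begin{equation}\label{eq:chi}
\chi(\bx,\bx')\ge0\quad\text{if $\bx\ne\bx'$ are perfect and $z_\bx\le z_{\bx'}$}.
\end{equation}

\subsection{Mutations do not suffice}

Let $b=5/8$, so that $\Per=19/8$ and $\Vol=39/64$. Since $\Per^2/\Vol=361/39>64/7$, we have $7<z_\infty$. The vectors $(6,1,3)$ and $(35,6,-3)$ are perfect \cite{MMW}. The first has area $7/4$, so $c_M(7)\ge24/7$. Cremona moves reduce $(24;15,7^{\times7})$ to $(3;1)$, so equality holds. The optimal triangle is therefore $T(7/24,49/24)$.

For $\bx=(p,q,t)$ with $q>0$, put $u=p/q$, $\theta=t/q$, and
\[
h(\bx):=64\,\omega(A(\bx))/q=19(1+u)-7\theta .
\]

\begin{lemma}\label{lem:gap}
There is a neighborhood of $[392/3,400/3]$ that contains $h(\bx)$ for no perfect vector $\bx$ other than $(35,6,-3)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:chi} to $\bx$ and the two vectors above. For $\bx\ne(35,6,-3)$ it gives
\[
3\theta\ge7u-41\ \text{ if }u\le\tfrac{35}6,\qquad 3\theta\ge239-41u\ \text{ if }u\ge\tfrac{35}6,\qquad 3\theta\le7u-41\ \text{ if }u>6 .
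\]
By \eqref{eq:t}, we also have $|\theta|>\tau(u)$ when $u\ge35/6$. There are four cases.
\begin{itemize}
\item If $u\le35/6$, then $h\le(8u+344)/3\le1172/9<392/3$.
\item If $35/6<u\le6$ and $\theta>0$, then $h<19(1+u)-7\tau(u)$. This function is convex, so $h\le\max(386/3,126)<392/3$.
\item If $u>6$ and $\theta>0$, then $3\tau(u)<7u-41$, so $5u^2-65u+209>0$. This forces $u>7.1$, and $h\ge(8u+344)/3>400.8/3$.
\item If $u>35/6$ and $\theta<0$, then $3\tau(u)<41u-239$, so $209u^2-2443u+7139>0$. This forces $u>u_0:=(2443+3\sqrt5)/418$. Hence $h>19(1+u_0)+7\tau(u_0)=(344u_0-1616)/3$. The quadratic is negative at $252/43$, so $u_0>252/43$, and the last bound exceeds $400/3$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose there are quadrilaterals $Q_k=OXVY$, obtained by mutation, whose edges on the axes have lengths at least $7/24-o(1)$ and $49/24-o(1)$. After reflecting in the diagonal if necessary, the long edge is $OY$. The affine perimeter is $19/8$, so $|OY|\le25/12+o(1)$.

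By \cite[Theorem 1.1.4, Lemma 2.1.4, Definition 2.3.1]{M2}, the vertex $Y$ is described by an integral vector $\bx$ satisfying \eqref{eq:t}, with $q>0$. The nodal ray at $Y$ is $(q,-p)$, the edge $YV$ has direction $(q^2,1-pq)$, and $64|OY|=h(\bx)$. In the notation of \cite{M2}, $\bx=\bx_\la$ if we did not reflect, and $\bx=(6q_\rho-p_\rho,q_\rho,-t_\rho)$ if we did.

If $p\le0$, then \eqref{eq:t} gives $|\theta|\le3-u$, so $h\le40$, which is too small. Thus $p>0$. The vertex then gives a $(p,q)$-unicuspidal curve, and $\bx$ is perfect, by \cite[Theorem D]{McSi} and \cite[Theorem G]{MS1}; see \cite[Corollary 1.2.1]{M2}. By Lemma~\ref{lem:gap}, $\bx=(35,6,-3)$ for large $k$.

Hence $|OY|=25/12$, and $|OX|\to7/24$, and the affine length of $YV$ tends to zero. The direction of $YV$ is fixed, so $V\to Y$. Then $2\Area(Q_k)\to\frac7{24}\cdot\frac{25}{12}=\frac{175}{288}$. This is a contradiction, since $2\Area(Q_k)=\Vol=\frac{39}{64}$.
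\end{proof}

\subsection{Full fillings}

We use the following result of Cristofaro-Gardiner--Magill--McDuff \cite[Corollary 1.2.7]{CGMM}. It is stated for convex toric domains, and applies to $H_b$ and $P_b$ by \cite[Theorem 1.4]{AADT}:
\begin{equation}\label{eq:irr}
c_M(z)>V(z)\quad\text{for all irrational }z<z_\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Suppose $[\omega]=A$ is $(p,q)$-perfect, and let $T=T(q,(pq-1)/q)$. Twice its area is $A^2=\Vol$, and $a_1+a_2<p+q=\Per$. By \eqref{eq:positivity}, $T$ satisfies Theorem~\ref{thm:visible}(iii). So it gives a full filling before $z_\infty$. For $H_b$, this direction is \cite[Proposition 1.3.5]{M2}.

Conversely, let a triangle $T$ give a full filling at $z<z_\infty$. By \eqref{eq:irr}, $z=p/q$ is rational. Choose a fan $\Sigma$ of size $N$ that contains $(p,q)$ and has vectors on both sides of it. By Lemma~\ref{lem:nef}, the class $L=L_T$ is nef. It has $L^2=0$, it is positive on $D_0$ and on $G:=G_{(p,q)}$, and it vanishes on the other $G_v$.

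We claim that $L$ is proportional to the fiber class $F$ of a ruling of $M_\Sigma$. Contract $(-1)$-curves on which $L$ vanishes until none remain. The image of $L$ is nef, has square zero, and is negative on the canonical class. By the cone theorem, it is the sum of a pseudoeffective class and a positive multiple of an extremal rational curve $F$. Then $L\cdot F=0$, so $F$ is not a $(-1)$-curve. By the Hodge index theorem, $F^2=0$ and $F$ is proportional to $L$. This proves the claim.

Since $F\cdot D_\Sigma=2$, the curves $D_0$ and $G$ are sections. The two chains into which $G$ divides the exceptional locus lie in fibers. These fibers are distinct, because both chains meet $G$. Let $r_1,r_2$ be the numbers of components of the two fibers that are not in $D_\Sigma$. Both are at least $1$, since $\pi$ does not contract a fiber. The Picard number of $M_\Sigma$ is $N+2$, so $(N-1)+r_1+r_2-2\le N$.

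Hence one of the two fibers consists of a chain and a single further curve $C$. This curve is negative and meets the chain, so $A=\pi_*C$ is perfect by Lemma~\ref{lem:curves}. Finally, $[\omega]=\pi_*L$ is proportional to $\pi_*F$, which is a multiple of $A$.
\end{proof}

\section{The classification for polydisks}\label{s:poly}

We prove the three parts of Theorem~\ref{thm:poly} in order. For $\zeta\ge z_*$ put $\bv(\zeta):=(\zeta,1,\tau(\zeta))$, and give $P$ a symplectic form in class $A(\bv(\zeta))$. Then $\Per=1+\zeta$ and $\Vol=\zeta$. So this is a rescaling of the manifold $P_b$ with $\acc(b)=\zeta$, normalized so that $V(\zeta)=\ell(\zeta)=1$. We write $c$ for its embedding function. For a perfect vector $\bx$ with class $A$, put
\[
f_\bx(\zeta):=\chi(\bx,\bv(\zeta))=\omega(A)-p,\qquad g_\bx(\zeta):=\chi(\bv(\zeta),\bx)=\omega(A)-q\zeta .
\]
Let $J_\bx$ be the set where both are negative; this agrees with the earlier definition. By Theorem~\ref{thm:function}(i), the point $\zeta$ is obstructed if and only if it lies in $J_\bx$ for some perfect $\bx$.

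\subsection{The unobstructed set}

Suppose $t>0$ and $z_\bx>z_*$. Then $f_\bx$ and $g_\bx$ are strictly convex. At $z_\bx$ both equal $\tau(q\tau-t)/8$, which is negative by \eqref{eq:t}. The larger of the two is $f_\bx$ to the right of $z_\bx$, and $g_\bx$ to the left. So $J_\bx$ is an interval containing $z_\bx$. A zero of $f_\bx$ to the right of $z_\bx$ is necessarily its right endpoint $z_\bx^+$, and a zero of $g_\bx$ to the left is its left endpoint $z_\bx^-$.

All vectors in $\Cc$ are perfect by \cite[Corollary 1.2.5]{M2}. Write $[\bx,\bx']:=p'q-pq'$. Every triple $w\Tt$ obtained from a seed satisfies
\begin{equation}\label{eq:triple}
\begin{gathered}
\chi(\bx_\la,\bx_\mu)=\chi(\bx_\mu,\bx_\rho)=\chi(\bx_\la,\bx_\rho)=0,\\
[\bx_\la,\bx_\mu]=t_\rho,\qquad[\bx_\mu,\bx_\rho]=t_\la,\qquad[\bx_\la,\bx_\rho]=t_\la t_\rho-t_\mu,\\
4\le t_\la,t_\rho<t_\mu,\qquad 0<q_\la,q_\rho<q_\mu .
\end{gathered}
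\end{equation}
One checks this for the seeds and then by induction; see also \cite[Section 2.2, Corollary 3.2.8]{M2}. In particular, the centers satisfy $z_\la<z_\mu<z_\rho$.

\begin{lemma}\label{lem:limit}
Let $\Lambda>1$ satisfy $\Lambda+\Lambda^{-1}=t_\la$. The centers of the middle entries of $x^k\Tt$ decrease to $z_\la^+$, and $\bv(z_\la^+)$ is a positive multiple of $\Lambda\bx_\mu-\bx_\rho$. Similarly, the centers of the middle entries of $y^k\Tt$ increase to $z_\rho^-$.
\end{lemma}

\begin{proof}
The middle entries of $x^k\Tt$ satisfy $\bx_{k+1}=t_\la\bx_k-\bx_{k-1}$, with $\bx_0=\bx_\mu$ and $\bx_{-1}=\bx_\rho$. So $\bx_k/q_k$ converges to a positive multiple of $\Lambda\bx_\mu-\bx_\rho$. The centers decrease to some $\zeta\ge z_\la$, and by \eqref{eq:t} the limit is $\bv(\zeta)$. Since $\chi(\bx_\la,\bx_k)=0$ for all $k$, we get $f_\la(\zeta)=0$. Hence $\zeta=z_\la^+$. The argument for $y$ is the same.
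\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(i)]
Put $I(\Tt):=[z_\la^+,z_\rho^-]$. Lemma~\ref{lem:limit}, applied to $\Tt$, $x\Tt$ and $y\Tt$, shows that $I(\Tt)$ is the disjoint union of the nondegenerate intervals $I(x\Tt)$, $J_\mu$ and $I(y\Tt)$.

Fix a seed and an infinite sequence of mutations of it. We claim that the nested intervals shrink to a point. If the sequence is eventually constant, this is Lemma~\ref{lem:limit}. Otherwise $q_\la,q_\rho\to\infty$. After a mutation, $[\bx_\la,\bx_\rho]$ is the $t$-coordinate of the discarded entry, so it is less than $\max(t_\la,t_\rho)$. The ratios $t/q$ are bounded by a constant $C$ depending on the seed. Thus $z_\rho-z_\la\le C/\min(q_\la,q_\rho)\to0$, as claimed.

So removing the intervals $J_\bx$, for $\bx$ an entry of some $w\Tt$, from the interval $[z_\la,z_\rho]$ of a seed $\Tt$ leaves a Cantor set. Each of its points $\zeta$ has an {\bf address}, which is an infinite sequence of mutations. The middle entries $\bx_k$ along the address satisfy $\bx_k/q_k\to\bv(\zeta)$. Let $\bx$ be any perfect vector. By \eqref{eq:chi}, for large $k$ one of $\chi(\bx,\bx_k)$ and $\chi(\bx_k,\bx)$ is nonnegative. Passing to the limit gives $\zeta\notin J_\bx$. Hence $\zeta$ is unobstructed.

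The intervals $[z_\la,z_\rho]$ of the seeds $\mathcal B_n$ cover $[7,\infty)$. Those of the seeds $R\mathcal B_n$ cover $(6,7]$, and $S^i$ maps $(6,\infty)$ onto $(s_i,s_{i-1})$ for $i\ge1$. So these intervals cover $(z_*,\infty)$ except for the points $s_i$, and $K$ is the union of the Cantor sets. Each $s_i$ is a limit of points of $K$. The sets $J_\bx$ are open, so $s_i$ is unobstructed too.
\end{proof}

The next lemma shows that $\Cc$ accounts for all the perfect classes that matter. McDuff and Siegel have announced a classification of the perfect classes of $P$; see \cite[Section 1]{M2}.

\begin{lemma}\label{lem:tight}
Let $\zeta\in K$ and let $\bx$ be perfect with $p\ge q$. If $z_\bx<\zeta$ and $f_\bx(\zeta)=0$, then $\bx\in\Cc$ and $\zeta=z_\bx^+$. If $z_\bx>\zeta$ and $g_\bx(\zeta)=0$, then $\bx\in\Cc$ and $\zeta=z_\bx^-$.
\end{lemma}

\begin{proof}
Suppose first that $z_\bx>z_*$. If $t\le0$, then $8\omega(A)\ge(p+q)(1+\zeta)$. As $(1+u)^2>8u$ for $u>z_*$, this gives $\omega(A)>\min(p,q\zeta)$, contrary to the hypothesis. So $t>0$, and it remains to show that $\bx\in\Cc$. The point $z_\bx\in J_\bx$ is obstructed, so by part (i) it lies in $J_{\bx'}$ for some $\bx'\in\Cc$. By \eqref{eq:t}, $\bx=q\,\bv(z_\bx)+(0,0,r)$ with $r>0$. Hence $\chi(\bx,\bx')$ and $\chi(\bx',\bx)$ are both negative, and \eqref{eq:chi} forces $\bx=\bx'$.

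Now suppose $1\le z_\bx<z_*$. We must show that $f_\bx(\zeta)\ne0$. By \eqref{eq:t}, $t\in\{0,\pm2\}$. If $t=0$, then $8\omega(A)=(p+q)(1+\zeta)>p(1+1/z_*)(1+z_*)=8p$, as required.

If $t=\pm2$, then $p^2-6pq+q^2=-4$. Repeatedly applying $S^{-1}$ shows that $\bx=S^i(1,1,\pm2)$ for some $i\ge0$. Write $S^{-i}\bv(\zeta)=(p',q',t')$, so that $t'^2=p'^2-6p'q'+q'^2$. By the invariance of $\chi$, the equation $f_\bx(\zeta)=0$ says that $t'=\pm(p'-3q')$, and then $q'=0$. This forces $i\ge1$ and $\zeta=s_{i-1}\notin K$.
\end{proof}

\subsection{The staircases}

For decreasing staircases, the key point is that the steps rise above the line $\ell$. There Theorem~\ref{thm:function} applies.

\begin{lemma}\label{lem:above}
For every triple obtained from a seed and every $\zeta\ge z_\la^+$, the class $A=A(\bx_\mu)$ satisfies $\mu_A(z_\mu)>\ell(z_\mu)$.
\end{lemma}

\begin{proof}
Write $\bx_\mu=(p,q,t)$. We must show that $pq\,\Per-(p+q)\,\omega(A)>0$. The ratio $8\omega(A)/\Per=p+q-t\tau(\zeta)/(1+\zeta)$ decreases with $\zeta$, so we may take $\zeta=z_\la^+$. By Lemma~\ref{lem:limit} we may rescale so that $[\omega]=A(\Lambda\bx_\mu-\bx_\rho)$. Then \eqref{eq:triple} gives
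\[
\omega(A)=\Lambda(pq-1)-pq_\rho,\qquad\Per=\Lambda(p+q)-(p_\rho+q_\rho),
\]
and so
\begin{equation}\label{eq:above}
pq\,\Per-(p+q)\,\omega(A)=\Lambda(p+q)-pt_\la=\frac q\Lambda\,(\Lambda^2-z_\mu).
\end{equation}
We have $\Lambda^2>t_\la^2-3$. Also $z_\mu<z_\la+2$, since the interval of each seed has length at most $2$. If $z_\la<7$, then $z_\mu<9<t_\la^2-3$ because $t_\la\ge4$. If $z_\la\ge7$, then \eqref{eq:t} gives $t_\la^2-3\ge(z_\la-3)^2-3>z_\la+2$. In both cases \eqref{eq:above} is positive.
\end{proof}

\begin{rmk}
Identity \eqref{eq:above} holds for $H$ as well. For $\bx_\la=(6,1,3)$ we have $\Lambda^2<7<z_\mu$, so the steps lie below $\ell$. These are the steps of the decreasing staircase in \cite[Example 4.3.3]{M2}, where mutations fail to reach them. By Theorem~\ref{thm:function}(ii), no almost toric fibration can.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(ii)]
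Let $\zeta\in K$, so that $c(\zeta)=1$. The function $c$ is nondecreasing and $c(z)/z$ is nonincreasing. If $\zeta=z_\bx^+$, these facts and $c\ge\mu_{A(\bx)}$ give $c=1$ on $[z_\bx,\zeta]$. If $\zeta=z_\bx^-$, they give $c=z/\zeta$ on $[\zeta,z_\bx]$. This proves the two ``only if'' statements. A Cantor set has no isolated points, so $\zeta$ is not of both forms.

{\bf Increasing staircases.} Suppose $c$ is smooth on $(\zeta-\eps,\zeta)$. Let $I$ be a component of the subset where $c>V$. By Theorem~\ref{thm:function}(iii), on $I$ the function $c$ is either constant or a multiple of $z$. It equals $V$ at the right endpoint of $I$. A multiple of $z$ lies below $V$ to the left of their intersection, so $c$ is constant on $I$. Then $c>V$ at the left endpoint of $I$, which must therefore be $\zeta-\eps$. So there is only one component. It is dense by \eqref{eq:irr}, and hence $c=1$ on $(\zeta-\eps,\zeta)$.

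This value is attained by a perfect vector $\bx$, and we may take $p\ge q$. Then $z_\bx<\zeta$ and $f_\bx(\zeta)=0$, so $\zeta=z_\bx^+$ by Lemma~\ref{lem:tight}. For every other $\zeta\in K$ there is thus an increasing staircase, and it is ATF-visible by Theorem~\ref{thm:B}.

{\bf Decreasing staircases.} Suppose $\zeta$ is not of the form $z_\bx^-$. By Lemma~\ref{lem:limit}, its address contains infinitely many $x$-mutations. Whenever a triple on the address is followed by $x$, we have $z_\la^+\le\zeta<z_\mu$. So by Lemma~\ref{lem:above}, the set $U:=\{z>\zeta\mid c(z)>\ell(z)\}$ accumulates at $\zeta$.

Suppose $c$ is smooth on $U\cap(\zeta,\zeta+\eps)$, and let $I$ be a component of this set. Again $c$ is constant or a multiple of $z$ on $I$, and it equals $\ell$ at the left endpoint. A constant lies below $\ell$ to the right of their intersection, so $c$ is a multiple of $z$ on $I$. Then $c>\ell$ at the right endpoint of $I$, which must be $\zeta+\eps$. So there is only one component, it is all of $(\zeta,\zeta+\eps)$, and $c=z/\zeta$ there.

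This gives a perfect vector with $z_\bx>\zeta$ and $g_\bx(\zeta)=0$. By Lemma~\ref{lem:tight}, $\zeta=z_\bx^-$, which is a contradiction. So $c$ has infinitely many nonsmooth points in $U$. By Theorem~\ref{thm:function}, they come from visible embeddings and obstructions.
\end{proof}

\subsection{The special points}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(iii)]
Let $\zeta=s_i$, and write $S^{i+1}(1,0,1)=(p_0,q_0,1)$. This vector is $q_0\bv(\zeta)$, and $p_0^2-6p_0q_0+q_0^2=1$. The vector $\bx=S^{i+1}(1,1,2)$ is perfect by \cite[Corollary 1.2.5]{M2}. Its center is less than $z_*$, and $f_\bx(\zeta)=0$ because $\chi((1,1,2),(1,0,1))=0$. So $c=1$ on $[z_\bx,\zeta]$. It remains to show that $c$ is linear just to the right of $\zeta$.

{\bf The case $i\ge1$.} By Example~\ref{ex:six}, $c\ge\ell$ on $[\zeta,6]$. By \eqref{eq:formula}, equality holds if $\mu_A\le\ell$ on $[\zeta,\infty)$ for every perfect class $A=A(\bx)$. This is clear if $z_\bx\le\zeta$, since then $\mu_A$ is constant there and $\mu_A(\zeta)\le1$.

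Suppose $z_\bx>\zeta$. The ratio $\mu_A/\ell$ is largest at $z_\bx$, so we need $(p+q)\,\omega(A)\ge pq\,\Per$. Rescale so that $[\omega]=A(p_0,q_0,1)$. Put
\[
k:=pq_0-qp_0\ge1,\qquad\beta:=(p-3q)(p_0-3q_0)-8qq_0 .
\]
Both $p/q$ and $p_0/q_0$ exceed $3+\sqrt8$, so $\beta>0$. By \eqref{eq:t}, $\beta^2=t^2-8+8k^2\ge t^2$. Hence
\[
8\omega(A)=(p+q)(p_0+q_0)-t=4(pq_0+qp_0)+\beta-t\ge4(pq_0+qp_0).
\]
It follows that
\[
2(p+q)\,\omega(A)-2pq\,\Per\ge(p+q)(pq_0+qp_0)-2pq(p_0+q_0)=(p-q)k>0 .
\]

{\bf The case $i=0$.} Here $\zeta=6$, $b=4/3$, and the two spheres have areas $3/2$ and $2$. The exceptional class $(4,3;2^{\times6},1)$ gives $c(z)\ge(z+6)/12$ on $[6,7]$. We show that equality holds near $6$ by comparing with $H_{1/5}$. The proof of \cite[Theorem 6]{ICERM} shows that $E(1,z)$ embeds in $\frac{5(z+6)}{24}H_{1/5}$ for $z>6$ close to $6$.

By \cite{Mc09,CG}, both problems are ball packing problems, and these are invariant under Cremona moves. Let $z=6+12/n$, with $n$ large and rational. Let $\mathbf w$ be the weight sequence of $E(24,2n-24)$. After scaling by $2n$, the desired embedding into $P$ corresponds to the first vector below. Five Cremona moves, which do not affect $\mathbf w$, give
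\begin{align*}
\big(5n+7;\ 2n+4,\ (2n)^{\times5},\ n+3,\ 24,\ \mathbf w\big)
&\to\big(4n+10;\ n+7,\ (n+3)^{\times3},\ (2n)^{\times3},\ 24,\ \mathbf w\big)\\
&\to\big(2n+20;\ n+7,\ (n+3)^{\times3},\ 10^{\times3},\ 24,\ \mathbf w\big)\\
&\to\big(n+31;\ n+7,\ 14^{\times3},\ 10^{\times3},\ 24,\ \mathbf w\big)\\
&\to\big(n+27;\ n+3,\ 14,\ 10^{\times5},\ 24,\ \mathbf w\big)\\
&\to\big(n+13;\ n-11,\ 10^{\times6},\ 0,\ \mathbf w\big).
\end{align*}
Put $m=n-12$. The known embedding into $H_{1/5}$ at $6+12/m$ corresponds to the vector $(5m+5;\ m+1,\ (2m)^{\times6},\ \mathbf w)$. Apply Cremona moves to $(2m)^{\times3}$, to the remaining $(2m)^{\times3}$, and then to $(m+5)^{\times3}$. The result is $(m+25;\ m+1,\ 10^{\times6},\ \mathbf w)$, which is the last vector above without its zero entry. So the embedding into $P$ exists. By continuity, $c(z)=(z+6)/12$ for all $z\ge6$ close to $6$.
\end{proof}

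\end{document}
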